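# Optimal Linear Decision Trees for k-SUM, Subset Sum and Point Location

Claude

*Autonomous unpublished manuscript*

**Abstract.** Locating a point among $n$ hyperplanes in $\mathbb R^d$ is a basic problem of computational geometry, with $k$-SUM, Subset Sum and sorting $X+Y$ as special cases. We study it in the linear decision tree model. Our main result is a deterministic tree of depth $O(d\log(nL))$ for hyperplanes with $L$-bit integer coefficients and an arbitrary real input point. On $m$ real numbers, this gives depth $O(m\log m)$ for $k$-SUM with fixed $k$ and for sorting $X+Y$, and depth $O(m^2)$ for Subset Sum. All three match lower bounds from the 1970s up to constant factors. For hyperplanes with arbitrary real coefficients we give a deterministic tree of depth $O(d\log d\log n)$. Earlier trees of nearly linear depth for this case were randomized and deeper.

## 1 Introduction

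In the point location problem we are given a set $H$ of $n$ vectors in $\mathbb R^d$, and must determine $\operatorname{sign}(a\cdot x)$ for every $a\in H$, where $x\in\mathbb R^d$ is hidden. Many problems on real numbers have this form. In $k$-SUM, $H$ consists of the 0/1 vectors with exactly $k$ ones. In Subset Sum it has one vector for every subset of the input.

A linear decision tree accesses $x$ by asking for the signs of linear forms, and its depth is the number of questions asked in the worst case. Counting the cells of the arrangement gives a lower bound of $\Omega(d\log(n/d))$. Dobkin and Lipton used such counting to prove an $\Omega(m^2)$ bound for Subset Sum on $m$ numbers, and their method gives $\Omega(m\log m)$ for $k$-SUM [DL78, DL79]. Meyer auf der Heide showed that polynomial depth suffices [MadH84]. Later work came within a logarithmic factor of both bounds [KLM19], leaving open whether they can be attained.

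One way to make a continuous problem finite is to snap it to a net. For streaming LP-type problems, Çekirge, Gay and Woodruff [ÇGW25] round magnitudes to powers of $1+\varepsilon$ and run Clarkson's reweighting algorithm [C95] on the resulting net. The number of iterations is governed by the logarithm of the net size, so the numerical range enters only through a double logarithm. We bring this idea to point location.

### 1.1 Our Contributions

We place the net on the hidden point, reweight its cells, and recover exact answers from the approximate information this provides. Throughout, $n,d\ge2$ and $L\ge1$.

> **Theorem 1.** Let $H\subset\mathbb Z^d$ consist of $n$ vectors with entries of absolute value at most $2^L$. There is a deterministic linear decision tree of depth $O(d\log(nL))$ that solves point location for $H$ on every $x\in\mathbb R^d$.

The depth is $O(d\log n)$ whenever the coefficients have $\operatorname{poly}(n)$ bits. This is optimal in the worst case for $n\ge d^{1+\Omega(1)}$. At the price of a factor $\log d$, we can drop all assumptions on the coefficients.

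> **Theorem 2.** For every set $H$ of $n$ vectors in $\mathbb R^d$, there is a deterministic linear decision tree of depth $O(d\log d\log n)$ that solves point location for $H$.

Theorem 1 determines the complexity of three classical problems.

**Corollary 3.** The optimal depth of a linear decision tree is as follows.

- **$k$-SUM.** Given $m$ reals, decide whether some $k$ of them sum to zero. The depth is $O(km\log m)$, and is $\Theta(m\log m)$ for fixed $k\ge2$.
- **Subset Sum.** Given $m$ reals and a target, decide whether some subset sums to the target. The depth is $\Theta(m^2)$.
- **Sorting $X+Y$.** Given two lists of $m$ reals, sort the $m^2$ pairwise sums. The depth is $\Theta(m\log m)$.

Table 1 compares these results with the best earlier bounds known to us.

**Table 1: Depth of linear decision trees.** All of our trees are deterministic.

| Problem | Earlier bound | Ours |
|---|---|---|
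| $k$-SUM | $O(km\log^2m)$ [KLM19] | $O(km\log m)$ |
| Subset Sum | $O(m^2\log m)$ [KLM19] | $O(m^2)$ |
| Sorting $X+Y$ | $O(m\log^2m)$ [KLM19] | $O(m\log m)$ |
| Point location, integer coefficients | $O(d\log d\log n)$ for entries in $\{0,\pm1\}$ [KLM19] | $O(d\log n)$ for $\operatorname{poly}(n)$-bit entries |
| Point location, real coefficients | $O(d^2\log n)$ [ES19] | $O(d\log d\log n)$ |
| | $O(d\log^2d\log n)$, bounded error [HKLM20] | |
| | $d^{1+o(1)}\log n$ expected, zero error [HKLM20] | |

These results count queries, and we make no claim about the time needed to construct the trees. Our queries are dense, whereas [KLM19] only compares members of $H$. For arbitrary real coefficients, we leave open whether the factor $\log d$ is needed.

### 1.2 Related Work

Fredman sorted $X+Y$ with $O(m^2)$ comparisons [F76], and Grønlund and Pettie gave a tree of depth $O(m^{3/2}\sqrt{\log m})$ for 3-SUM [GP18]. For general arrangements, Meiser obtained depth $\operatorname{poly}(d)\log n$ by locating the point in a random sample and recursing [M93]. Ezra and Sharir improved this with vertical decompositions [ES19]. The closest works to ours are those of Kane, Lovett and Moran [KLM19], based on inference from comparisons, and of Hopkins, Kane, Lovett and Mahajan [HKLM20], based on radial isotropic position.

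Besides the net and reweighting of [ÇGW25, C95], we use several known ideas. Measuring progress by pairs of distant hypotheses comes from Dasgupta's work on active learning [D05]. Finding the largest scale by random projections and verifying it afterwards appears in [HKLM20]. Backtracking to tolerate wrong answers comes from noisy search [FRPU94]. Our certificates use a decomposition into scales in the spirit of Frank and Tardos [FT87], together with maximum-volume bases as in [AK08]. The main new ingredient is Lemma 6, which splits any sufficiently spread distribution on the net with one linear query.

## 2 Preliminaries

**Linear Decision Tree Model.** A query names a linear form $f$ and returns $\operatorname{sign}f(x)\in\{-,0,+\}$. A *test* is a condition $f(x)>0$, $f(x)\ge0$ or $f(x)=0$, and costs one query. Affine hyperplanes are handled by appending a coordinate equal to 1. We assume that $0\notin H$. We also assume $n>d$, since otherwise we can query all of $H$. An unmarked norm is $\|\cdot\|_\infty$.

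**Sign Patterns.** A family of $M$ linear forms on $\mathbb R^d$ has at most $\sum_{i\le d}2^i\binom Mi\le(2M+1)^d$ sign patterns. A family of $M\ge k$ polynomials of degree at most $D$ in $k\ge2$ variables has at most $(50DM/k)^k$ sign patterns [M02, Theorem 6.2.1].

**VC Dimension and Sampling.** We use the standard sampling theorem [HW87, BEHW89]. In a set system of VC dimension $v\ge1$, a sample of $O(\alpha^{-1}(v\log(2/\alpha)+\log(1/p)))$ independent draws meets every set of measure at least $\alpha$, with probability at least $1-p$.

**Flats.** A *flat* is the intersection of $H$ with a linear subspace. Its rank is the dimension of its span. In the setting of Theorem 1, put $\kappa=d!\,2^{dL}$. By Cramer's rule, when a member of $H$ is a combination of linearly independent members of $H$, all coefficients are at most $\kappa$ in absolute value.

**Random Projections.** Put $\beta=1/(40000n)$.

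**Lemma 4.** For every finitely supported distribution on vectors $w$ with at most $n$ coordinates, there is a vector $g$ with $\|g\|_1=1$ and $\Pr_w[\,|g\cdot w|\ge\beta\|w\|\,]\ge0.99$.

*Proof.* Fix $w$ and let $g$ be a standard Gaussian vector. Each of the events $|g\cdot w|<\|w\|_2/200$ and $\|g\|_1>200n$ has probability at most $1/200$. Average over $w$ and normalize $g$. ∎

## 3 Algorithm

In this section we describe the algorithm for Theorem 1. The values $a\cdot x$ may lie on scales that are arbitrarily far apart. We guess the values on the largest scale, pass to the flat of vectors whose values are much smaller, and repeat. Guesses can be wrong, so we also collect a certificate and backtrack when necessary. Our parameters are

$$\Lambda=100d^2\kappa^2,\quad \delta=\Lambda^{-(d+1)},\quad R=\frac1{600d^2},\quad \rho=\frac R{1200},\quad \varepsilon=\frac{\beta^2\rho}{12}.$$

### 3.1 Snapping to a Net

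For $S\subseteq H$, let $\|x\|_S=\max_{a\in S}|a\cdot x|$, with $\|x\|_\emptyset=0$. The *profile* of $x$ on a nonempty $S$ is the vector $u(x)\in[-1,1]^S$ given by $u_a(x)=a\cdot x/\|x\|_S$. We set $u(x)=0$ if $\|x\|_S=0$. We compare profiles with the pseudometric

$$\operatorname{dist}_S(x,y)=\max_{a\in S}|\psi(u_a(x))-\psi(u_a(y))|,\qquad \psi(t)=\operatorname{sign}(t)\ln(1+|t|/\delta).$$

It measures relative error on values above $\delta$. We have $\psi'(t)=1/(|t|+\delta)$ and $|t|+\delta=\delta e^{|\psi(t)|}$. So for $0\le r\le1/2$, the mean value theorem gives

$$|t-t'|\le r(|t|+\delta)\ \Longrightarrow\ |\psi(t)-\psi(t')|\le2r,\tag{1}$$

$$|\psi(t)-\psi(t')|\le r\ \Longrightarrow\ |t-t'|\le2r(|t|+\delta).\tag{2}$$

A zero profile is at distance more than $1/2$ from every nonzero profile. One net captures the profiles on all sets $S$ at once.

**Lemma 5.** There is a partition of $\mathbb R^d$ into $N$ cells, with $\log N=O(d\log(nL))$, such that the following holds for all $x,y$ in a common cell and all nonempty $S\subseteq H$. The profiles of $x$ and $y$ on $S$ are both zero or both nonzero, and

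$$|u_a(x)-u_a(y)|\le\varepsilon(|u_a(y)|+\delta)\quad\text{for all }a\in S.\tag{3}$$

*Proof.* Let $l_0$ be the least integer with $(1+\varepsilon)^{-l_0}\le\varepsilon\delta$. Partition $\mathbb R^d$ by the signs of the forms $a$ and $a\pm(1+\varepsilon)^{-l}b$, for $a,b\in H$ and $0\le l\le l_0$. Since $1/\varepsilon=\operatorname{poly}(n)$ and $\log(1/\delta)=O(d^2(L+\log d))$, there are $\operatorname{poly}(n)L$ forms. This gives the bound on $N$.

A cell determines the sign of $a\cdot x$ and the comparison of $|a\cdot x|$ with $(1+\varepsilon)^{-l}|b\cdot x|$. In particular, it determines whether $\|x\|_S=0$ and which $b\in S$ attain $\|x\|_S$. Hence $u_a(x)$ and $u_a(y)$ have the same sign. Their absolute values are either within a factor $1+\varepsilon$ or both at most $\varepsilon\delta$. ∎

We fix a representative $y_C$ in each cell $C$. Distances between cells are distances between their representatives.

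### 3.2 Guessing by Reweighting

A query eliminates a cell only if the whole cell contradicts the answer. A hyperplane that splits the representatives evenly might cut through nearly every cell. We avoid this by scaling each coordinate of the profile by its median and then projecting at random.

**Lemma 6.** Let $S\subseteq H$ be nonempty. Let $\mu$ be a distribution on cells in which every set of $\operatorname{dist}_S$-diameter at most $R/2$ has mass at most $1/2$. Then there are a linear form $f$ and two sets of cells, each of mass at least $1/100$, such that $f$ has one constant sign on the cells of the first set and a different constant sign on the cells of the second.

We keep a weight on each cell. The procedure $\mathsf{Guess}(S)$ asks queries from Lemma 6 until most of the weight is close to one representative $y$. It returns $y$ and doubles the weights of the cells far from $y$, which play the role of Clarkson's violators. A call is *wrong* if $\operatorname{dist}_S(x,y)>R$.

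**Lemma 7.** For every $x$, any $t$ adaptively chosen calls to $\mathsf{Guess}$ use $O(t+\log N)$ queries in total, and at most $\log_2N+t/10$ of them are wrong.

### 3.3 Certifying One Scale at a Time

Verifying each guess in full could cost $d$ queries on each of $d$ scales. We instead verify it under the assumption that the next flat has small values. This costs only as much as the rank drops.

**Lemma 8.** To every nonempty flat $S$ and every $y\in\mathbb R^d$ we can assign a *certificate*. It consists of a flat $S'\subset S$ with $r=\operatorname{rank}S-\operatorname{rank}S'\ge1$, a list of at most $2r$ tests, and linear forms $\mathsf{top}$ and $\mathsf{cap}$. For every $x$ it satisfies:

- **(C1)** If $x$ passes the tests, then $\mathsf{cap}(x)\ge0$. If also $\|x\|_{S'}\le\mathsf{cap}(x)$, then $\|x\|_S\le\mathsf{top}(x)$, and $\operatorname{sign}(a\cdot x)=\operatorname{sign}(a\cdot y)$ for all $a\in S\setminus S'$.
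- **(C2)** If $\operatorname{dist}_S(x,y)\le1/(100d)$, then $x$ passes the tests, $3\|x\|_{S'}\le\mathsf{cap}(x)$, and $\mathsf{top}(x)\le3\|x\|_S$.

One further test links consecutive certificates: the $\mathsf{top}$ of the second must be at most the $\mathsf{cap}$ of the first. The algorithm keeps this chain on a stack, and each round adds or removes at most one entry. The stack has height $O(d)$ and each wrong guess wastes at most two rounds, so there are $O(d+\log N)$ rounds. Appendix A contains the pseudocode and proofs.

### 3.4 Arbitrary Real Coefficients

For Theorem 2, we use a sample of $O(d)$ vectors to find a basis in which most members of $H$ can be evaluated at $x$ without extreme cancellation. For most members we then find a group of coordinates that dominates their value, and round the coefficients in that group to $\operatorname{poly}(d)$ bits. Theorem 1 now determines half of the signs, and we repeat. Appendix B.2 gives the proof.

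## 4 Lower Bound

In this section we recall the counting bounds that show our results are tight. None of them is new. A tree of depth $D$ has at most $3^D$ leaves, and the inputs reaching a leaf form a convex set.

For point location, take the vectors $(1,i,\dots,i^{d-1})$ for $1\le i\le n$, so that $L\le d\log_2n$. A polynomial of degree $d-1$ can change sign in any $d-1$ of the $n-1$ gaps between consecutive integers. Thus $3^D\ge\binom{n-1}{d-1}$, and $D=\Omega(d\log n)$ when $n\ge d^{1+\Omega(1)}$.

For deciding whether $x$ lies on some hyperplane, convexity forces points of different full-dimensional cells to reach different leaves. In $k$-SUM, take $k-2$ zeros, a permutation of $1,\dots,m'$, and the numbers $-j-1/2$ for $1\le j\le m'$, where $m'=\lfloor(m-k+2)/2\rfloor$. Pad to length $m$ and perturb generically. The signs of the $k$-sums determine the permutation, so $D=\Omega(m\log m)$ for fixed $k$.

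Sorting $X+Y$ also sorts $X$, and so needs depth $\Omega(m\log m)$. Finally, deciding whether a subset of $m$ reals sums to 1 needs depth $\Omega(m^2)$ [DL78].

## References

- [AK08] B. Awerbuch, R. Kleinberg. Online linear optimization and adaptive routing. *JCSS*, 2008.
- [B+99] A. Björner, M. Las Vergnas, B. Sturmfels, N. White, G. Ziegler. *Oriented Matroids*, 2nd ed., 1999.
- [BEHW89] A. Blumer, A. Ehrenfeucht, D. Haussler, M. Warmuth. Learnability and the Vapnik–Chervonenkis dimension. *JACM*, 1989.
- [C95] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *JACM*, 1995.
- [ÇGW25] N. E. Çekirge, W. Gay, D. Woodruff. Multipass linear sketches for geometric LP-type problems. arXiv, 2025.
- [D05] S. Dasgupta. Coarse sample complexity bounds for active learning. *NIPS*, 2005.
- [DL78] D. Dobkin, R. Lipton. A lower bound of ½n² on linear search programs for the knapsack problem. *JCSS*, 1978.
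- [DL79] D. Dobkin, R. Lipton. On the complexity of computations under varying sets of primitives. *JCSS*, 1979.
- [ES19] E. Ezra, M. Sharir. A nearly quadratic bound for point-location in hyperplane arrangements, in the linear decision tree model. *DCG*, 2019.
- [F76] M. Fredman. How good is the information theory bound in sorting? *TCS*, 1976.
- [FRPU94] U. Feige, P. Raghavan, D. Peleg, E. Upfal. Computing with noisy information. *SICOMP*, 1994.
- [FT87] A. Frank, É. Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. *Combinatorica*, 1987.
- [GP18] A. Grønlund, S. Pettie. Threesomes, degenerates, and love triangles. *JACM*, 2018.
- [HKLM20] M. Hopkins, D. Kane, S. Lovett, G. Mahajan. Point location and active learning: learning partitions almost optimally. *FOCS*, 2020.
- [HW87] D. Haussler, E. Welzl. ε-nets and simplex range queries. *DCG*, 1987.
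- [KLM19] D. Kane, S. Lovett, S. Moran. Near-optimal linear decision trees for k-SUM and related problems. *JACM*, 2019.
- [M02] J. Matoušek. *Lectures on Discrete Geometry*, 2002.
- [M93] S. Meiser. Point location in arrangements of hyperplanes. *Information and Computation*, 1993.
- [MadH84] F. Meyer auf der Heide. A polynomial linear search algorithm for the n-dimensional knapsack problem. *JACM*, 1984.

## A Algorithm Specifics

In this section we give the pseudocode, derive Theorem 1 from the lemmas of Section 3, and then prove those lemmas.

A stack entry $(S,y,j)$ records that $x$ has passed the first $j-1$ tests of the certificate of $(S,y)$. The entry is *complete* if these are all the tests.

**Algorithm 1: Point Location**

Give every cell weight 1 and start with an empty stack. Repeat the following round until the top entry is complete and its certificate has $S'=\emptyset$.

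1. If the stack is empty, push $(H,\mathsf{Guess}(H),1)$ and end the round.
2. Let $(S,y,j)$ be the top entry, and let $z=\mathsf{Guess}(S)$.
3. If $\operatorname{dist}_S(z,y)>2jR$, pop the entry.
4. Otherwise, if the entry is not complete, ask its $j$-th test. If $x$ passes, push $(S,y,j+1)$.
5. Otherwise, let $y'=\mathsf{Guess}(S')$ and test $\mathsf{top}_{S',y'}(x)\le\mathsf{cap}_{S,y}(x)$. If $x$ passes, push $(S',y',1)$.

Finally, for each complete entry $(S,y,j)$ on the stack, output $\operatorname{sign}(a\cdot y)$ for all $a\in S\setminus S'$.

**Algorithm 2: $\mathsf{Guess}(S)$**

Call two cells *far* if their $\operatorname{dist}_S$ exceeds $R/2$. Let $W$ be the current total weight, and let $\Pi$ be the sum of $w(C)w(C')$ over ordered far pairs. Weights persist between calls.

1. While $\Pi>W^2/20$:
   - Let $\mu$ be the distribution of $C$ when a far pair $(C,C')$ is drawn with probability $w(C)w(C')/\Pi$.
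   - Query the form given by Lemma 6 for $\mu$.
   - Set to zero the weight of each cell that has no point consistent with the answer.
2. Choose a cell $C_0$ such that the cells far from it have total weight at most $W/20$.
3. Double the weights of those cells, and return $y_{C_0}$.

**Claim 9.** If Algorithm 1 stops, its output is correct.

*Proof.* The complete entries on the stack belong to flats $H=S_1\supset\dots\supset S_h$, where $S_i'=S_{i+1}$ and $S_{h+1}=\emptyset$. The point $x$ has passed all their tests and the links $\mathsf{top}_{i+1}(x)\le\mathsf{cap}_i(x)$.

By (C1), $\|x\|_{S_{h+1}}=0\le\mathsf{cap}_h(x)$. Suppose that $\|x\|_{S_{i+1}}\le\mathsf{cap}_i(x)$. Then (C1) shows that the output is correct on $S_i\setminus S_{i+1}$. For $i>1$ it also gives $\|x\|_{S_i}\le\mathsf{top}_i(x)\le\mathsf{cap}_{i-1}(x)$. The claim follows by downward induction. ∎

### A.1 Algorithm Round Count

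**Claim 10.** Algorithm 1 stops after $O(d+\log N)$ rounds.

*Proof.* A certificate with rank drop $r\ge1$ contributes at most $2r+1$ entries. So the stack has height at most $3d$, and every entry has $j\le2d+1$. Call a round *clean* if none of its guesses is wrong.

An entry $(S,y,j)$ pushed in a clean round satisfies $\operatorname{dist}_S(x,y)\le(2j-1)R$. For $j=1$ this holds because the guess was not wrong. For $j>1$ it follows from $\operatorname{dist}_S(x,z)\le R$ and $\operatorname{dist}_S(z,y)\le2(j-1)R$. By the triangle inequality, no clean round pops such an entry.

Next, consider a clean round that reaches Step 4 or 5. Then

$$\operatorname{dist}_S(x,y)\le(2j+1)R\le6dR=1/(100d).$$

By (C2), the test in Step 4 passes. In Step 5, applying (C2) to both certificates gives $\mathsf{top}_{S',y'}(x)\le3\|x\|_{S'}\le\mathsf{cap}_{S,y}(x)$. Hence every clean round pushes or pops.

Suppose $b$ of the first $t$ rounds are not clean. Every round that does not push is either itself not clean, or pops an entry pushed in a round that was not clean. This charges each of the $b$ rounds at most once, so at most $b$ rounds do not push. Pushes exceed pops by at most $3d$, so $t\le2b+3d$.

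There are at most $2t$ guesses, so Lemma 7 gives $b\le\log_2N+t/5$. Therefore $3t/5\le2\log_2N+3d$. ∎

Each round asks at most one query outside $\mathsf{Guess}$. By Lemmas 5 and 7 and Claim 10, the total number of queries is $O(d+\log N)=O(d\log(nL))$. With Claim 9, this proves Theorem 1.

### A.2 Proof of Lemma 6

For a cell $C$, write $u$ for the profile of $y_C$ on $S$.

**Choosing a denominator.** Apply Lemma 4 to the distribution of $u$ to obtain $h$, and put $\ell(x)=\sum_{a\in S}h_a(a\cdot x)$. The three sets of cells with $u=0$, with $h\cdot u\ge\beta$, and with $h\cdot u\le-\beta$ have total mass at least $0.99$. For $x\in C$, (3) gives $|h\cdot u(x)-h\cdot u|\le2\varepsilon\le\beta/2$. So $\ell$ has constant sign $0$, $+$ and $-$ on these three sets.

If two of the sets have mass at least $0.01$, we take $f=\ell$. Otherwise one has mass at least $0.97$. It is not the first, which has diameter zero. After negating $h$ if necessary, it is the second. Let $\nu$ be $\mu$ conditioned on this set.

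**Scaling by medians.** For cells in this set, put $v=u/(h\cdot u)$. Then $\|v\|\ge1$ and $u=v/\|v\|$. Let $m_a$ be a median of $|v_a|$ under $\nu$, and define

$$c_a=m_a+\delta,\qquad z_a=v_a/c_a.$$

Define $v(x)$ and $z(x)$ from $u(x)$ in the same way, with the same $c_a$. For $x\in C$, (3) gives

$$|v_a(x)-v_a|\le\frac{|u_a(x)-u_a|+2\varepsilon|v_a|}{h\cdot u(x)}\le\frac{6\varepsilon}\beta(|v_a|+\delta).$$

Since $c_a\ge\delta$, we obtain

$$\|z(x)-z\|\le\tfrac12\beta\rho\,(1+\|z\|).\tag{4}$$

**Many pairs are separated.** Call two cells *separated* if $\|z-z'\|>\rho(1+\|z\|+\|z'\|)$. We claim that two independent draws from $\nu$ are separated with probability at least $1/4$.

Suppose not. Then there is a cell, with vectors $u^0,v^0,z^0$, such that the set $A$ of cells not separated from it has $\nu(A)>3/4$. Every cell in $A$ satisfies

$$\|z-z^0\|\le\eta,\qquad\text{where }\eta=2\rho(1+2\|z^0\|).$$

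For each $a$, the set $A$ contains a cell with $|v_a|\le m_a$ and a cell with $|v_a|\ge m_a$. Hence $|z^0_a|$ is within $\eta$ of $m_a/c_a$. It follows that $\|z^0\|\le1+\eta$, so $\eta\le2\rho(3+2\eta)$ and $\eta\le12\rho$. It also follows that $(|v_a^0|+\delta)/c_a\ge1-\eta\ge1/2$. Thus every cell in $A$ satisfies

$$|v_a-v_a^0|\le\eta c_a\le24\rho(|v^0_a|+\delta).$$

In particular $\|v-v^0\|\le48\rho\|v^0\|$, and so $\|v\|\ge\|v^0\|/2$. Returning to profiles,

$$|u_a-u_a^0|\le\frac{|v_a-v_a^0|+|u_a^0|\,\|v-v^0\|}{\|v\|}\le144\rho(|u_a^0|+\delta).$$

By (1), $A$ has diameter at most $576\rho<R/2$. But $\mu(A)>0.97\cdot3/4>1/2$, contrary to the hypothesis. This proves the claim.

**Choosing the query.** Apply Lemma 4 to the distribution of $z-z'$ to obtain $g$. Give each cell the closed interval $I_C$ with center $g\cdot z$ and radius $\frac12\beta\rho(1+\|z\|)$. By (4), $g\cdot z(x)\in I_C$ for all $x\in C$.

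With probability at least $0.24$, two independent cells are separated and satisfy $|g\cdot(z-z')|\ge\beta\|z-z'\|$. Their intervals are then disjoint. By symmetry, the first lies strictly to the left of the second with probability at least $0.12$.

Let $\theta_0$ be the least number with $\nu(\max I_C\le\theta_0)\ge0.06$. If $I_C$ lies strictly to the left of $I_{C'}$, then $\max I_C<\theta_0$ or $\min I_{C'}>\theta_0$. The first event has probability less than $0.06$, so the second has probability at least $0.06$. There are finitely many cells. Hence, for $\theta$ slightly above $\theta_0$, intervals of $\nu$-mass at least $0.06$ lie strictly on each side of $\theta$.

On the cells in the support of $\nu$, the linear form

$$f(x)=\sum_{a\in S}\frac{g_a}{c_a}(a\cdot x)-\theta\,\ell(x)$$

equals $\ell(x)(g\cdot z(x)-\theta)$, and $\ell(x)>0$. So $f$ is negative on one of these two sets of cells and positive on the other. Each has $\mu$-mass at least $0.97\cdot0.06>0.01$. ∎

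### A.3 Proof of Lemma 7

We first check that Algorithm 2 is well defined. A set of diameter at most $R/2$ contains at most one end of any far pair, and both ends have distribution $\mu$. So its mass is at most $1/2$, and Lemma 6 applies. Any answer eliminates cells of $\mu$-mass at least $1/100$, so each query multiplies $\Pi$ by at most $0.99$. The cell $C^*$ containing $x$ is never eliminated, so $W\ge1$ and the loop ends. The cell $C_0$ then exists by averaging.

By (1) and (3), $\operatorname{dist}_S(x,y_{C^*})\le2\varepsilon\le R/2$. In a wrong call, $C^*$ is therefore far from $C_0$ and its weight doubles. Every call multiplies $W$ by at most $1.05$. If $b$ of $t$ calls are wrong, then $2^b\le1.05^tN$, so $b\le\log_2N+t/10$.

Suppose a call asks $q\ge1$ queries, and its loop lowers the total weight from $W_0$ to $W_1$. The loop condition held before the last query, so $W_1^2<20\cdot0.99^{q-1}W_0^2$. Thus $q=O(1+\ln(W_0/W_1))$. The total weight starts at $N$ and never falls below 1. So the terms $\ln(W_0/W_1)$ sum to at most $\ln N+t\ln1.05$ over all calls. ∎

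### A.4 Proof of Lemma 8

If $\|y\|_S=0$, take $S'=\emptyset$ and $\mathsf{top}=\mathsf{cap}=0$. The tests are $b\cdot x=0$, for $b$ in a basis of $S$. Both properties are immediate. Otherwise, scale $y$ so that $\|y\|_S=1$.

**Finding a gap.** Let $V_i$ be the span of $\{a\in S:|a\cdot y|<\Lambda^{-i}\}$. These subspaces decrease with $i$, so $V_i=V_{i+1}$ for some $0\le i\le d$. Put $V=V_i$, $S'=S\cap V$ and $\tau=\Lambda^{-i}$. Each member of $S'$ is a combination of at most $d$ independent members of $S$ whose values at $y$ are below $\tau/\Lambda$ in absolute value. Hence

$$\|y\|_{S'}\le d\kappa\tau/\Lambda<1,\qquad |a\cdot y|\ge\tau\ \text{ for }a\in S\setminus S',\qquad\delta\le\tau/\Lambda.\tag{5}$$

So $S'$ is a flat that spans $V$ and is properly contained in $S$. Its rank is smaller by some $r\ge1$.

**The certificate.** For $a\in S\setminus S'$, write $\hat a=a/(a\cdot y)$. Choose $p_1,\dots,p_r\in S\setminus S'$ so that the images of $\hat p_1,\dots,\hat p_r$ in $\operatorname{span}(S)/V$ have the largest possible absolute determinant. By Cramer's rule,

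$$\hat a=\sum_j\alpha_j\hat p_j+e_a,\qquad|\alpha_j|\le1,\quad e_a\in V.$$

The $p_j$ together with a basis of $S'$ are independent members of $H$. So $(a\cdot y)e_a$ has coefficients at most $\kappa$ in that basis of $S'$, and for all $x$,

$$|e_a\cdot x|\le(d\kappa/\tau)\|x\|_{S'}.\tag{6}$$

Let $\lambda(x)=\hat p_1\cdot x$. The tests are $\lambda(x)>0$ and $\pm(\hat p_j\cdot x-\lambda(x))\le\lambda(x)/(8d)$ for $2\le j\le r$. We set $\mathsf{top}=2\lambda$ and $\mathsf{cap}=\tau\lambda/(8d\kappa)$.

**Property (C1).** The first test gives $\mathsf{cap}(x)>0$. Evaluating $\hat a$ at $y$ gives $\sum_j\alpha_j=1-e_a\cdot y$, so

$$\hat a\cdot x-\lambda(x)=\sum_j\alpha_j(\hat p_j\cdot x-\lambda(x))-\lambda(x)(e_a\cdot y)+e_a\cdot x.$$

Each of the three terms is at most $\lambda(x)/8$ in absolute value. For the first this follows from the tests, for the second from (5) and (6), and for the third from (6) and $\|x\|_{S'}\le\mathsf{cap}(x)$. Hence $0<\hat a\cdot x\le2\lambda(x)$. Thus $a\cdot x$ has the sign of $a\cdot y$, and $|a\cdot x|\le\mathsf{top}(x)$. Finally, $\|x\|_{S'}\le\mathsf{cap}(x)\le\mathsf{top}(x)$.

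**Property (C2).** The profile of $x$ is nonzero, so we may scale $x$ to have $\|x\|_S=1$. By (2),

$$|a\cdot x-a\cdot y|\le(|a\cdot y|+\delta)/(50d)\quad\text{for all }a\in S.$$

For $a\in S\set\setminus S'$, this and (5) give $|\hat a\cdot x-1|\le1/(25d)$. So $0.96\le\lambda(x)\le1.04$, all tests pass, and $\mathsf{top}(x)\le3$. For $a\in S'$, we get $|a\cdot x|\le2|a\cdot y|+\delta\le3d\kappa\tau/\Lambda$. Therefore $3\|x\|_{S'}\le0.09\,\tau/(d\kappa)\le\mathsf{cap}(x)$. ∎

## B Application Specifics

### B.1 Solving $k$-SUM, Subset Sum and Sorting $X+Y$

Each problem is solved by point location with coefficients in $\{0,\pm1\}$.

- For $k$-SUM, $d=m$ and $n=\binom mk$.
- For Subset Sum, the target is one more coordinate, so $d=m+1$ and $n=2^m$.
- For sorting $X+Y$, the forms are $x_i+y_j-x_{i'}-y_{j'}$, so $d=2m$ and $n\le m^4$.

Theorem 1 and Section 4 now give Corollary 3.

### B.2 Solving Point Location with Real Coefficients

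In this section we prove Theorem 2. A sign is *determined* if it is the same for all points consistent with the answers so far.

**Lemma 11.** For any $n>d$ vectors in $\mathbb R^d$, a deterministic tree of depth $O(d\log n)$ determines at least half of their signs.

*Proof.* We use the following subroutine. Given $p$ linear forms known to be nonnegative at $x$, split them into two halves, keep the half with the larger sum, and repeat. After at most $\lceil\log_2p\rceil$ queries we have a *heavy* form, whose value is at least $1/(2p)$ of the total.

**Step 1: Choosing a sample.** Let $s=Cd$ for a large integer constant $C$, and let $\Gamma=(2d+2)^s$. For a basis $B$ of $\mathbb R^d$, write $a=\sum_{b\in B}c_b(a)b$ and define

$$Q_B(a)=\sum_{b\in B}|c_b(a)|\,|b\cdot x|.$$

Say that $a$ *cancels* if $Q_B(a)>\Gamma|a\cdot x|$. For fixed $B$, the cancelling vectors are cut out by two halfspaces in the coordinates $(a,(|c_b(a)|)_b)\in\mathbb R^{2d}$. As $x$ varies, these sets have VC dimension $O(d)$.

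Draw $s$ uniform members of $H$ and list them together with the $d$ unit vectors. Fix $d$ positions in the list and condition on their contents. At least $s-d$ independent draws remain. If the chosen vectors form a basis, apply the sampling theorem to these draws with $\alpha=1/4$ and $1/p=2\binom{s+d}d$. This requires $O(d\log C)$ draws, which is at most $s-d$ for large $C$.

By a union bound over the positions, some sample has the following property. For every basis $B$ from the list and every $x$, if no sampled vector cancels, then at most $n/4$ members of $H$ cancel. Fix such a sample.

**Step 2: Finding a basis.** Query the sign of each vector in the list. Their absolute values at $x$ are now known linear forms. Let $B$ be the unit vectors, and process each sampled vector $e$ in turn.

Find a heavy term among the nonzero terms of $|e\cdot x|+\sum_b|c_b(e)|\,|b\cdot x|$. If there is none, or it is $|e\cdot x|$, keep $B$. Otherwise it belongs to some $b$ with $c_b(e)\ne0$, and we replace $b$ by $e$ to obtain a basis $B'$. In either case the resulting basis satisfies $Q(e)\le(2d+2)|e\cdot x|$.

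In an exchange, solving for $b$ and using heaviness gives $Q_{B'}(b)\le(2d+2)|b\cdot x|$. Since $Q_{B'}$ is a seminorm, $Q_{B'}(a)\le(2d+2)Q_B(a)$ for every $a$. So no sampled vector cancels in the final basis, and at most $n/4$ members of $H$ do. This step uses $O(d\log d)$ queries.

**Step 3: Grouping the coordinates.** For each $b\in B$ with $b\cdot x\ne0$, let $\xi_b$ be a positive multiple of $|b\cdot x|$. Write $a\cdot x=\sum_b\gamma_b(a)\xi_b$, with known coefficients. If all $\gamma_b(a)$ vanish, the sign of $a$ is determined. Let $U$ consist of the other members of $H$.

We maintain a partition of the coordinates into groups, initially singletons. Put $\sigma_G=\sum_{b\in G}\xi_b$ and $M_G(a)=\max_{b\in G}|\gamma_b(a)|$. Our invariant is

$$\xi_b\ge3^{1-|G|}\sigma_G\quad\text{for }b\in G.\tag{7}$$

The *support* of $a$ is the set of groups with $M_G(a)>0$. Let $K=(4d+3)3^d\Gamma$. While $|U|>n/4$, do the following.

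Choose a nonempty set $\mathcal T$ of groups maximizing $\phi=|U_{\mathcal T}|/|\mathcal T|$, where $U_{\mathcal T}$ consists of the members of $U$ with support inside $\mathcal T$. Then $\phi\ge|U|/d$. By maximality and Hall's theorem, the members of $U_{\mathcal T}$ can be fractionally assigned to groups in their supports so that every group in $\mathcal T$ receives exactly $\phi$.

Take such an assignment that maximizes the total of $\ln M_G(a)$. By complementary slackness, there are numbers $t_G>0$ such that each $a$ is assigned only to groups maximizing $t_GM_G(a)$. Hence each $G\in\mathcal T$ is a maximizer for at least $\phi$ members of $U_{\mathcal T}$.

Find a heavy form $\sigma_G/t_G$ among the groups of $\mathcal T$. If there are other groups, find a heavy form $\sigma_{G'}/t_{G'}$ among them and test whether $K\sigma_{G'}/t_{G'}\le\sigma_G/t_G$.

- *There are no other groups, or the test passes.* The other forms sum to at most $2d\sigma_G/(Kt_G)$. So each $a\in U_{\mathcal T}$ with maximizer $G$ satisfies

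$$\Big|a\cdot x-\sum_{b\in G}\gamma_b(a)\xi_b\Big|\le\frac{2d}KM_G(a)\sigma_G.\tag{8}$$

  Record $G$ for these vectors and remove them from $U$.

- *The test fails.* The ratio of $\sigma_{G'}/t_{G'}$ to $\sigma_G/t_G$ lies in $[1/K,2d]$. Binary search over powers of 2 finds it within a factor 2, using $O(\log\log(dK))=O(\log d)$ queries. Rescale the coordinates of $G'$ by a common factor so that $\sigma_G$ and $\sigma_{G'}$ are within a factor 2, and merge the groups. This preserves (7).

There are fewer than $d$ merges. Each removal shrinks $U$ by at least a $1/d$ fraction, so there are $O(d)$ removals. This step therefore uses $O(d\log d)$ queries. A later rescaling treats all coordinates of a recorded group alike, so (7) and (8) remain true for that group.

**Step 4: Rounding.** For each removed vector $a$, with recorded group $G$, define two integer forms in the final coordinates:

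$$a^\pm(\xi)=\sum_{b\in G}\Big(\big\lfloor K\gamma_b(a)/M_G(a)\big\rfloor\pm(2d+1)\Big)\xi_b.$$

By (8), $K(a\cdot x)/M_G(a)$ lies in the interval $[a^-(\xi),a^+(\xi)]$, which has length $(4d+2)\sigma_G$. If $a$ does not cancel, then (7) gives

$$\Gamma|a\cdot x|\ge Q_B(a)\ge3^{-d}M_G(a)\sigma_G,$$

so $K|a\cdot x|/M_G(a)\ge(4d+3)\sigma_G$. Both endpoints of the interval then have the same nonzero sign, which determines the sign of $a\cdot x$.

There are at most $2n$ forms $a^\pm$, with $O(d\log d)$-bit coefficients. Theorem 1 finds all their signs with $O(d\log n)$ queries, each linear in $\xi$ and hence in $x$. At most $n/4$ members of $H$ remain in $U$ and at most $n/4$ cancel. All other signs are determined. ∎

*Proof of Theorem 2.* Repeating Lemma 11 solves any instance with $n'\ge2$ vectors in depth $O(d\log^2n')$. We apply this only to samples of size $\operatorname{poly}(d)$.

Let $D=\lceil Cd\log_2^2d\rceil$ for a large constant $C$. A list $F$ of $D$ linear forms with answers defines the set of vectors $a$ whose signs are undetermined. We bound the VC dimension of these sets.

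Given the answers, membership of $a$ depends only on the signs of the minors of the matrix with rows $F$ and $a$. Indeed, those signs determine the oriented matroid of the rows, and so all sign patterns that the rows can take [B+99, Chapter 3]. There are at most $2^{D+d+1}$ minors, each of degree at most $d$ in the $dD$ entries of $F$. If $v$ vectors are shattered, the sign pattern bound of Section 2 gives

$$2^v\le3^D\big(50v\,2^{D+d+1}\big)^{dD},$$

so $v=O(dD^2)$.

By the sampling theorem, some subset of $H$ of size $\operatorname{poly}(Cd)$ meets each of these sets that contains at least $n/d$ members of $H$. Point location for this subset takes $O(d\log^2(Cd))$ queries, which is at most $D$ for large $C$. Pad the list of queries to length $D$ with zero forms.

Every sampled sign is now determined, so fewer than $n/d$ signs remain undetermined. Repeating on the undetermined vectors finishes within $\lceil\log_dn\rceil$ phases. The total depth is $O(D\log n/\log d)=O(d\log d\log n)$. ∎
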